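\documentclass[11pt]{amsart}
\usepackage[left=1.3in, right=1.3in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}
\newtheorem{Def}{Definition}
\newtheorem{Lm}{Lemma}[section]
\newtheorem{Prop}[Lm]{Proposition}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\eps{\varepsilon}
\def\al{\alpha}
\def\dt{\delta}
\def\id{\mathrm{id}}
\def\cC{\mathcal C}

\title[Periodic orbits near resonant elliptic fixed points]{Existence of periodic orbits near resonant elliptic fixed points of symplectic maps with application to systems with finitely many periodic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that an elliptic fixed point of a smooth symplectic map is formally linearizable or accumulated by periodic orbits, provided its frequencies satisfy a cone condition. No twist is assumed, and resonances of low order are allowed. The cone condition is also necessary. This determines all the elliptic linear parts, in every dimension, to which Birkhoff's theorem on area-preserving maps extends. As an application, a nondegenerate Hamiltonian diffeomorphism of $\C P^n$, or a nondegenerate dynamically convex Reeb flow, with finitely many periodic orbits is formally linearizable along at least two of them.
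\end{abstract}
\maketitle

\section{Introduction}
In \cite{B}, Birkhoff found periodic orbits near an elliptic fixed point of an area-preserving map. We describe his result in a setting that makes sense in every dimension.

Identify $(\R^{2n},\omega_0)$ with $\C^n$. For $\theta\in\R^n$, set
\[R_\theta(z_1,\ldots,z_n)=(e^{i\theta_1}z_1,\ldots,e^{i\theta_n}z_n).\]
A symplectic matrix is \emph{elliptic} if it is symplectically conjugate to some $R_\theta$. Let $\phi$ be a germ of a $C^\infty$ symplectic map with $\phi(0)=0$ and $D\phi(0)=R_\theta$. We are interested in two properties.
\begin{itemize}
\item[(P1)] The origin is \emph{accumulated by periodic orbits}: each of its neighborhoods contains an entire periodic orbit other than $\{0\}$.
\item[(P2)] The germ is \emph{formally linearizable}: its Taylor series is conjugate to $R_\theta$ by an invertible formal power series.
\end{itemize}

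\begin{Thm}[Birkhoff \cite{B}, see also \cite{SM}]\label{ThmB}
If $n=1$ and $\theta/2\pi$ is irrational, then $\phi$ satisfies {\rm(P1)} or {\rm(P2)}.
\end{Thm}

The classical counterpart in higher dimensions has much stronger hypotheses. To state it, we introduce the \emph{resonance lattice}
\[\Lambda=\{m\in\Z^n\ |\ \langle m,\theta\rangle\in2\pi\Z\}.\]

\begin{Thm}[Birkhoff--Lewis \cite{BL}, Moser \cite{M2}]\label{ThmBL}
Suppose that $\Lambda$ contains no $m$ with $1\le\sum|m_j|\le4$, so that $\phi$ has a normal form
\[z_j\mapsto z_j\exp i\Big(\theta_j+\sum_l\beta_{jl}|z_l|^2\Big)+O(|z|^4).\]
If $\det(\beta_{jl})\neq0$, then $\phi$ satisfies {\rm(P1)}.
\end{Thm}

Theorem \ref{ThmBL} is well suited to generic maps. It gives no information when the twist degenerates or when a resonance of low order is present, and a symmetry can force the latter. The gap between the two theorems leaves the following question.

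{\it For which $\theta\in\R^n$ does every symplectic germ with linear part $R_\theta$ satisfy {\rm(P1)} or {\rm(P2)}?}

Irrationality of all the $\theta_j/2\pi$ is not enough. Take $\theta=(t,-t)$ with $t/2\pi$ irrational, and compose $R_\theta$ with the time-1 map of the Hamiltonian
\begin{equation}\label{EqCounter}
N(z)=\mathrm{Re}\,(z_1^2z_2^2).
\end{equation}
Then $\mathrm{Im}\,(z_1^2z_2^2)$ strictly increases at every point outside the two axes, while on the axes the map is an irrational rotation. Neither (P1) nor (P2) holds.

The obstruction is that $\Lambda$ contains $(1,1)$, a vector without negative entries. We say that $\theta$ satisfies the \emph{cone condition} if
\begin{equation}\label{EqCone}
\Lambda\cap\Z_{\ge0}^n=\{0\}.
\end{equation}
This is the condition under which Moser \cite{M1} proved formal stability. It holds for all nonresonant $\theta$. It also holds for $\theta=t(a_1,\ldots,a_n)$ whenever the $a_j$ are positive integers and $t/2\pi$ is irrational. In that case $\Lambda$ has rank $n-1$, and the resonances $1:1$ and $1:2$ may occur.

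The main theorem reads as follows.

\begin{Thm}\label{ThmMain}
Suppose that $\theta$ satisfies \eqref{EqCone} and that $\phi$ is not formally linearizable. Then there are an integer $d\ge3$ and a number $c>0$ with the following property. For every sufficiently large $T$, at least $cT$ of the integers in $[cT,T]$ are minimal periods of periodic orbits of $\phi$ contained in the shell
\[c\,T^{-1/(d-2)}\le|z|\le c^{-1}T^{-1/(d-2)}.\]
In particular, $\phi$ satisfies {\rm(P1)}.
\end{Thm}

The integer $d$ is the degree of the first nonzero term of the normal form Hamiltonian. This term may be degenerate, may change sign and need not be integrable. There is no Diophantine assumption. Combined with a generalization of \eqref{EqCounter}, the theorem answers the question completely.

\begin{Thm}\label{ThmSharp}
For $\theta\in\R^n$, the following are equivalent.
\begin{itemize}
\item[(i)] The cone condition \eqref{EqCone} holds.
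\item[(ii)] Every $C^\infty$ symplectic germ with linear part $R_\theta$ satisfies {\rm(P1)} or {\rm(P2)}.
\item[(iii)] Every real analytic symplectic germ with linear part $R_\theta$ satisfies {\rm(P1)} or {\rm(P2)}.
\end{itemize}
\end{Thm}

The word ``formally'' cannot be dropped, because of the Anosov--Katok examples \cite{AK,FK}. For analytic germs it can be dropped under an arithmetic condition. Let $\lambda_1,\ldots,\lambda_{2n}$ be the numbers $e^{\pm i\theta_j}$, and set
\[\Omega(s)=\min\Big\{|\lambda^m-\lambda_j|\ \Big|\ m\in\Z^{2n}_{\ge0},\ 2\le\sum m_l\le s,\ 1\le j\le 2n,\ \lambda^m\ne\lambda_j\Big\}.\]

\begin{Thm}\label{ThmAnalytic}
Suppose that $\phi$ is real analytic, and that $\theta$ satisfies \eqref{EqCone} and the reduced Brjuno condition
\begin{equation}\label{EqBrjuno}
\sum_{\nu\ge0}2^{-\nu}\log\frac1{\Omega(2^{\nu+1})}<\infty.
\end{equation}
Then exactly one of the following holds: the origin is accumulated by periodic orbits, or $\phi$ is analytically conjugate to $R_\theta$.
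\end{Thm}

Our application concerns systems with finitely many periodic orbits, such as pseudo-rotations. For these systems the cone condition does not have to be assumed, since index theory forces it at two of the orbits. We call a system \emph{nondegenerate} if no linearized return map of a periodic orbit has a root of unity as an eigenvalue. A closed star-shaped hypersurface in $\R^{2n+2}$ is \emph{dynamically convex} if all its closed Reeb orbits have Conley--Zehnder index at least $n+2$.

\begin{Thm}\label{ThmFinite}
Consider either
\begin{itemize}
\item[(a)] a $C^\infty$ Hamiltonian diffeomorphism of $\C P^n$, or
\item[(b)] the Reeb flow on a $C^\infty$ dynamically convex hypersurface in $\R^{2n+2}$.
\end{itemize}
Suppose that the system is nondegenerate and has finitely many simple periodic orbits. Then at least two of these orbits are elliptic and have formally linearizable return maps.
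\end{Thm}

The proof of Theorem \ref{ThmMain} rests on the dual form of \eqref{EqCone}, which says that the closure of the powers of $R_\theta$ contains the flow of a positive definite quadratic form $Q$. Let $N$ be the first term of the normal form. For suitable $k$, the iterate $\phi^k$ is close to the identity at the scale $k^{-1/(d-2)}$, and up to a factor its generating function is close to $Q\mp N$. For at least one choice of sign this function has a mountain pass. Euler's identity keeps the mountain pass in a fixed ball, however degenerate $N$ is. We never use action-angle variables or invariant tori.

We turn to earlier work. The closest results are Theorems \ref{ThmB} and \ref{ThmBL}. Theorem \ref{ThmBL} has been given a global form by Conley and Zehnder \cite{CZ} and an infinite dimensional form by Bambusi and Berti \cite{BB}. It is also used in the generic existence theorems of Ginzburg and G\"urel \cite{GG1}. Variational proofs of the existence of small subharmonic solutions are due to Rabinowitz \cite{Ra} and to Benci and Fortunato \cite{BF}, under sign and growth assumptions on the nonlinear terms. Our use of Euler's identity is the compactness argument of Ambrosetti and Rabinowitz \cite{AR}. Approximating a near-identity iterate by a flow is a standard device, see \cite{GV} for a recent treatment at fully resonant fixed points. A different kind of fixed point that forces infinitely many periodic orbits is the symplectically degenerate maximum \cite{H,G,BSWX}, for which we refer to the survey \cite{GG2}. The index arguments in the proof of Theorem \ref{ThmFinite} follow Long and Zhu \cite{LZ} and Ginzburg and G\"urel \cite{GG3}. For convex hypersurfaces, the existence of two elliptic orbits is known \cite{LZ,HO}, and the new conclusion is linearizability to all orders. Finally, the count in Theorem \ref{ThmMain} is linear in $T$. It does not reach the quadratic growth asked about by Albach, Hryniewicz and Oancea in \cite{OP}.

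Section \ref{sctNF} contains the dual form of the cone condition and the normal form. In Section \ref{sctGF}, we study the model function $Q\mp N$ and construct generating functions close to it. Theorem \ref{ThmMain} is proved in Section \ref{sctProof}, and Theorems \ref{ThmSharp}, \ref{ThmAnalytic} and \ref{ThmFinite} in Section \ref{sctProofs}.

\section{Normal forms}\label{sctNF}
The material of this section is classical. We write $L=R_\theta$, and $B_\rho$ for the closed ball of radius $\rho$ about $0$. The Hamiltonian vector field of a function $H$ is $X_H=i\nabla H$, and its flow is $\phi_H^t$. Since $L$ is unitary, we have $X_{H\circ L}=L^{-1}X_H\circ L$. For $\xi\in\R^n$, the flow of
\[Q_\xi(z)=\frac12\sum_{j=1}^n\xi_j|z_j|^2\]
is $R_{t\xi}$.

\subsection{The dual cone}
Let $G$ be the closure of $\{L^k\ |\ k\in\Z\}$. It is a compact abelian group, and by Kronecker's theorem
\[G=\{R_\eta\ |\ \langle m,\eta\rangle\in2\pi\Z\ \text{ for all } m\in\Lambda\}.\]
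In particular $R_{t\xi}\in G$ for all $t\in\R$ if $\xi$ lies in the subspace $\Lambda^\perp\subset\R^n$. Define
\[\cC=\{\xi\in\Lambda^\perp\ |\ \xi_j>0,\ j=1,\ldots,n\}.\]

\begin{Lm}\label{LmDual}
Condition \eqref{EqCone} holds if and only if $\cC\ne\emptyset$. It implies that every $\theta_j/2\pi$ is irrational.
\end{Lm}
\begin{proof}
If $\xi\in\cC$ and $m\in\Z^n_{\ge0}\setminus\{0\}$, then $\langle m,\xi\rangle>0$, so $m\notin\Lambda$.

Suppose that $\cC=\emptyset$. Separating $\Lambda^\perp$ from the open positive orthant, we get a nonzero vector in $\mathrm{span}_\R\Lambda$ with nonnegative entries. The cone $\mathrm{span}_\R\Lambda\cap\R^n_{\ge0}$ is therefore nonzero. It is defined by rational linear conditions, so it contains a nonzero rational vector. A positive multiple of this vector lies in $\Lambda$, and \eqref{EqCone} fails.

If $\theta_j/2\pi$ is rational, then a positive multiple of the $j$-th basis vector lies in $\Lambda$, and again \eqref{EqCone} fails.
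\end{proof}

\subsection{The first resonant term}
The next lemma holds for every $\theta$.

\begin{Lm}\label{LmNF}
The germ $\phi$ fails to be formally linearizable if and only if, after a smooth symplectic change of coordinates tangent to the identity,
\begin{equation}\label{EqNF}
L^{-1}\phi(z)=z+X_N(z)+O(|z|^d),
\end{equation}
where $N$ is a nonzero real homogeneous polynomial of degree $d\ge3$ with $N\circ L=N$.
\end{Lm}
\begin{proof}
Suppose that $L^{-1}\phi=\id+Y+O(|z|^d)$, where $Y$ is homogeneous of degree $d-1$. This is always true for $d=3$. The terms of degree $d-2$ in the identity $(L^{-1}\phi)^*\omega_0=\omega_0$ show that $Y$ preserves $\omega_0$. Hence $Y=X_K$, with $K$ homogeneous of degree $d$.

The operator $F\mapsto F\circ L$ on homogeneous polynomials of degree $d$ is orthogonal for the $L^2$ product on the unit sphere. We can therefore write
\[K=N+F-F\circ L,\qquad N\circ L=N.\]
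The germ $\Psi=\phi_F^1$ equals $\id+X_F+O(|z|^{2d-3})$, and $2d-3\ge d$. It follows that
\[L^{-1}\Psi\phi\Psi^{-1}=(L^{-1}\Psi L)(L^{-1}\phi)\Psi^{-1}=\id+X_N+O(|z|^d).\]
If $N\ne0$, this is \eqref{EqNF}. If $N=0$, we repeat the step with $d+1$ in place of $d$. If the process never stops, the compositions of the maps $\Psi$ converge as formal power series to a linearization of $\phi$.

Conversely, assume \eqref{EqNF}, and suppose that $\Psi\circ\phi=L\Psi$ for an invertible formal series $\Psi$. The linear part of $\Psi$ commutes with $L$. Composing with its inverse, we may assume that $\Psi=\id+\Psi_2+\Psi_3+\cdots$. The terms of degree $d-1$ give
\[X_N=\Psi_{d-1}-L^{-1}\Psi_{d-1}\circ L.\]
Average both sides over the action of $G$ by conjugation. The left side is unchanged and the right side becomes zero, which contradicts $N\ne0$.
\end{proof}

\section{Construction of the generating functions}\label{sctGF}
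In this section and the next, $\phi$ is as in Theorem \ref{ThmMain}, and we use the coordinates of \eqref{EqNF}. Fix $\xi\in\cC$, and choose $\sigma\in\{1,-1\}$ such that $\sigma N$ takes a positive value.

\subsection{A model function}
Our model is
\[f=Q_\xi-\sigma N.\]
We show that all functions $C^1$ close to $f$ have a critical point in a fixed shell. We use the mountain pass theorem in the following form, see \cite{AR} and Chapter 1 of \cite{W}.

\begin{Prop}\label{PropMP}
Let $F$ be a smooth function on a Euclidean space, let $|z_*|>\rho_0>0$, and suppose that $\min_{|z|=\rho_0}F>\max\{F(0),F(z_*)\}$. Let $b=\inf_\gamma\max F\circ\gamma$, where $\gamma$ runs over the paths from $0$ to $z_*$. Then there is a sequence of points along which $F\to b$ and $\nabla F\to0$.
\end{Prop}

\begin{Lm}\label{LmModel}
There are $0<\rho_-<\rho_+$ and $\dt>0$ such that every smooth function $S$ on $B_{\rho_+}$ with
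\[|S-f|\le\dt,\qquad|\nabla S-\nabla f|\le\dt\]
has a critical point $z$ with $\rho_-\le|z|\le\rho_+$.
\end{Lm}
\begin{proof}
Since $d\ge3$ and $\sigma N$ is somewhere positive, there is $z_*\ne0$ with $f(z_*)\le0$. Since $Q_\xi$ is positive definite, there are $\rho_0\in(0,|z_*|)$ and $b_->0$ such that $f\ge3b_-$ on $\{|z|=\rho_0\}$. Choose $\rho_-\in(0,\rho_0)$ such that $f<b_-$ on $B_{\rho_-}$. Let $b_+$ be the maximum of $f$ on the segment $[0,z_*]$.

By Euler's identity,
\[d\cdot f(z)-\langle z,\nabla f(z)\rangle=(d-2)Q_\xi(z).\]
Hence $|z|\,|\nabla f(z)|\ge(d-2)Q_\xi(z)-d\cdot f(z)$. Using positive definiteness again, we find $\rho_1>|z_*|$ such that
\begin{equation}\label{EqFar}
|z|\ge\rho_1,\quad f(z)\le b_++3\quad\Longrightarrow\quad|\nabla f(z)|\ge2.
\end{equation}
Set $\rho_+=\rho_1+1$ and $\dt=\min\{b_-,1/3\}$.

Let $\chi:\R^{2n}\to[0,1]$ be a smooth function that equals $1$ on $B_{\rho_1}$, is supported in the interior of $B_{\rho_+}$, and satisfies $|\nabla\chi|\le2$. Given $S$, the function $F=f+\chi\cdot(S-f)$ is defined on $\R^{2n}$, and
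\[|F-f|\le\dt,\qquad|\nabla F-\nabla f|\le3\dt\le1.\]
We have $F(0),F(z_*)\le b_-$, and $F\ge2b_-$ on $\{|z|=\rho_0\}$. So Proposition \ref{PropMP} applies, and $2b_-\le b\le b_++1$.

By \eqref{EqFar}, we have $|\nabla F|\ge1$ on $\{|z|\ge\rho_1,\ F\le b_++2\}$. The sequence of Proposition \ref{PropMP} therefore has a limit point $z$, which is a critical point of $F$ with $F(z)=b$ and $|z|<\rho_1$. Near $z$ we have $F=S$. Finally $f(z)\ge b-\dt\ge b_-$, so $|z|>\rho_-$.
\end{proof}

\subsection{The rescaled iterates}
For $r>0$, put $\phi_r(z)=r^{-1}\phi(rz)$ and $h=r^{d-2}$. The map $\phi_r$ is symplectic. For small $r$ it is defined on $B_{\rho_++2}$, and by \eqref{EqNF} and Taylor's formula
\begin{equation}\label{EqScaled}
L^{-1}\phi_r=\id+h(X_N+e_r),\qquad\|e_r\|_{C^1(B_{\rho_++2})}=O(r).
\end{equation}

\begin{Def}
Let $\eps>0$. A positive integer $k$ is $\eps$-admissible if
\[\|L^k-R_{-\sigma\eps\xi}\|<\eps^2\qquad\text{and}\qquad r:=(\eps/k)^{1/(d-2)}\le\eps.\]
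\end{Def}

From now on $r$ is tied to $k$ by this formula, so that $kh=\eps$. In the rest of this section, all constants, including those implicit in $O(\cdot)$, are independent of $\eps$ and $k$.

\begin{Lm}\label{LmIterate}
There is $M>0$ such that the following holds for all sufficiently small $\eps$ and all $\eps$-admissible $k$. The iterates $\phi_r^l$, $0\le l\le k$, are defined on $B_{\rho_++1}$, where they satisfy
\begin{equation}\label{EqDrift}
|L^{-l}\phi_r^l(z)-z|\le M\eps\, l/k.
\end{equation}
On the same ball, the map $\psi=\phi_r^k$ satisfies
\begin{equation}\label{EqPsi}
\psi(z)=z-\sigma\eps X_f(z)+O(\eps^2),\qquad D\psi(z)=I+O(\eps).
\end{equation}
\end{Lm}
\begin{proof}
Since $N\circ L=N$, equation \eqref{EqScaled} gives
\[L^{-l-1}\phi_rL^l=\id+hY_l,\qquad Y_l=X_N+L^{-l}e_r\circ L^l.\]
The map $L$ is an isometry and $r\le\eps$. Hence there is $M$ such that, on $B_{\rho_++2}$ and for all $l$,
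\[|Y_l|\le M,\qquad\|DY_l\|\le M,\qquad Y_l=X_N+O(\eps).\]
Assume $M\eps\le1$ and let $z\in B_{\rho_++1}$. The points $z^{(l)}=L^{-l}\phi_r^l(z)$ obey
\[z^{(l+1)}=z^{(l)}+hY_l(z^{(l)}).\]
By induction, for $l\le k$ they are defined, lie in $B_{\rho_++2}$ and satisfy $|z^{(l)}-z|\le Mlh$. This is \eqref{EqDrift}.

It follows that $Y_l(z^{(l)})=X_N(z)+O(\eps)$. Summing over $l$, and applying the chain rule, we get
\[z^{(k)}=z+\eps X_N(z)+O(\eps^2),\qquad\Big\|\frac{\partial z^{(k)}}{\partial z}-I\Big\|\le(1+Mh)^k-1\le e^{M\eps}-1.\]
By admissibility, $L^k=I-\sigma\eps X_{Q_\xi}+O(\eps^2)$ as linear maps. Now \eqref{EqPsi} follows from $\psi(z)=L^kz^{(k)}$ and $N-\sigma Q_\xi=-\sigma f$.
\end{proof}

\subsection{The generating function of an iterate}
We use Poincar\'e's generating function, whose variable is the midpoint of $z$ and $\psi(z)$.

\begin{Lm}\label{LmGF}
For all sufficiently small $\eps$ and all $\eps$-admissible $k$, there is a smooth function $S$ on $B_{\rho_+}$ such that
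\begin{itemize}
\item $\|S-f\|_{C^1(B_{\rho_+})}=O(\eps)$;
\item every critical point of $S$ is a fixed point of $\psi=\phi_r^k$.
\end{itemize}
\end{Lm}
\begin{proof}
Let $g=(\id+\psi)/2$. By \eqref{EqPsi}, for small $\eps$ we have $|g-\id|\le1/2$ and $\|Dg-I\|\le1/2$ on $B_{\rho_++1}$. For $w\in B_{\rho_+}$, the map $z\mapsto w-(g(z)-z)$ is a contraction of $B_{\rho_++1}$ into its interior. Hence $g$ has a smooth inverse on $B_{\rho_+}$, and $g^{-1}(w)=w+O(\eps)$. Define a vector field on $B_{\rho_+}$ by
\[V=(\psi-\id)\circ g^{-1}.\]
By \eqref{EqPsi}, $V=-\sigma\eps X_f+O(\eps^2)$.

We have $DV(w)=2(A-I)(A+I)^{-1}$, where $A=D\psi(g^{-1}(w))$ is symplectic. For all vectors $u,v$,
\[\omega_0\big((A-I)u,(A+I)v\big)+\omega_0\big((A+I)u,(A-I)v\big)=2\omega_0(Au,Av)-2\omega_0(u,v)=0.\]
Thus $V$ preserves $\omega_0$. The ball is simply connected, so $V=-\sigma\eps X_S$ for a function $S$ with $S(0)=0$. Then $\nabla S=\nabla f+O(\eps)$, and integration along rays gives $S=f+O(\eps)$.

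If $\nabla S(w)=0$, then $z=g^{-1}(w)$ is fixed by $\psi$, and so $w=g(z)=z$.
\end{proof}

\section{Proof of Theorem \ref{ThmMain}}\label{sctProof}
Fix $\eps>0$ so small that Lemmas \ref{LmIterate} and \ref{LmGF} apply, that the functions $S$ satisfy the hypothesis of Lemma \ref{LmModel}, and that $M\eps\le\min\{1,\rho_-/2\}$. The argument has three steps.

\medskip
{\bf Step 1.} {\it For every $\eps$-admissible $k$, the map $\phi$ has a periodic orbit $O_k$ whose minimal period $l_k$ divides $k$ and which lies in the shell $r\rho_-/2\le|z|\le r(\rho_++1)$.}

By Lemmas \ref{LmModel} and \ref{LmGF}, the map $\phi_r^k$ has a fixed point $z$ with $\rho_-\le|z|\le\rho_+$. By \eqref{EqDrift}, all points of its $\phi_r$-orbit have norm between $\rho_-/2$ and $\rho_++1$. We let $O_k$ be the $\phi$-orbit of $rz$.

\medskip
{\bf Step 2.} {\it There is $\kappa>0$ such that, for all large $T$, the interval $[T/2,T]$ contains at least $\kappa T$ integers that are $\eps$-admissible.}

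Since $\xi\in\Lambda^\perp$, the set $\{U\in G\ |\ \|U-R_{-\sigma\eps\xi}\|<\eps^2\}$ is a nonempty open subset of $G$. Its translates by powers of $L$ cover $G$, and by compactness finitely many of them do. So the integers $k$ for which $L^k$ lies in this set have bounded gaps. The condition $r\le\eps$ holds for all large $k$.

Steps 1 and 2 already prove (P1). It remains to count minimal periods.

\medskip
{\bf Step 3.} {\it There is $\eta>0$ such that, for all large $T$, at most $\kappa T/2$ of the $\eps$-admissible integers $k\in[T/2,T]$ have $l_k\le\eta T$.}

Let $k\in[T/2,T]$ be $\eps$-admissible, let $z$ be the point of Step 1, and write $l=l_k$. Since $\phi_r^l(z)=z$, inequality \eqref{EqDrift} gives $|L^{-l}z-z|\le l/k$. Some coordinate of $z$ satisfies $|z_j|\ge\rho_-/\sqrt n$. For this $j$, with $\al_j=\theta_j/2\pi$, we get
\[4\,\mathrm{dist}(l\al_j,\Z)\le|e^{il\theta_j}-1|\le\frac{\sqrt n\,l}{\rho_-k}.\]
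Put $K=\sqrt n/(2\rho_-)$ and $I_j=[\al_j-K/T,\al_j+K/T]$. We have shown that some $I_j$ contains a fraction with denominator $l$. Its reduced denominator is at most $l$ and divides $k$.

Let $q_T$ be the least denominator of a fraction in $I_1\cup\cdots\cup I_n$. The $\al_j$ are irrational by Lemma \ref{LmDual}, so $q_T\to\infty$ as $T\to\infty$.

Distinct reduced fractions with denominators in $[2^s,2^{s+1})$ are at least $4^{-s-1}$ apart. So $I_j$ contains at most $1+8K4^s/T$ of them. Each of their denominators divides at most $2^{-s}T$ integers in $[1,T]$. The number of $\eps$-admissible $k\in[T/2,T]$ with $l_k\le\eta T$ is therefore at most
\[n\sum_{q_T/2<2^s\le\eta T}\big(2^{-s}T+8K2^s\big)\le\Big(\frac{4n}{q_T}+16nK\eta\Big)T.\]
Choosing $\eta$ with $16nK\eta\le\kappa/4$ proves Step 3.

\medskip
By Steps 2 and 3, at least $\kappa T/2$ of the $\eps$-admissible $k\in[T/2,T]$ have $l_k\in(\eta T,T]$. An integer in $(\eta T,T]$ divides at most $1/\eta$ integers in $[1,T]$. Hence these $l_k$ take at least $\kappa\eta T/2$ distinct values. For all these $k$, the number $r=(\eps/k)^{1/(d-2)}$ is comparable to $T^{-1/(d-2)}$. The change of coordinates in Lemma \ref{LmNF} alters $|z|$ by a bounded factor, so Step 1 places the orbits $O_k$ in the required shell. This proves the theorem.\qed

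\section{Proof of Theorems \ref{ThmSharp}, \ref{ThmAnalytic} and \ref{ThmFinite}}\label{sctProofs}
\subsection{Necessity of the cone condition}
We prove Theorem \ref{ThmSharp}. Theorem \ref{ThmMain} shows that (i) implies (ii), and (ii) clearly implies (iii). Suppose that (i) fails. We construct a counterexample to (iii), modeled on the classical examples of instability at a resonance (see \cite{SM}).

Let $J$ be the set of $j$ for which $\theta_j/2\pi$ is rational. We define a holomorphic polynomial $P$ as follows.
\begin{itemize}
\item If $J\ne\emptyset$, choose an integer $q\ge3$ with $q\theta_j\in2\pi\Z$ for all $j\in J$, and put $P=\sum_{j\in J}z_j^q$.
\item If $J=\emptyset$, choose a nonzero $m\in\Lambda\cap\Z^n_{\ge0}$, and put $P=\prod_jz_j^{3m_j}$.
\end{itemize}
In both cases $P$ is homogeneous of degree $d\ge3$, and $P\circ L=P$. Let $N=\mathrm{Re}\,P$ and $\phi=L\circ\phi_N^1$. This is a real analytic symplectic germ of the form \eqref{EqNF}. By Lemma \ref{LmNF} it does not satisfy (P2).

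The Cauchy--Riemann equations give $X_N=\nabla\,\mathrm{Im}\,P$. Hence
\[\mathrm{Im}\,P(\phi(z))\ge\mathrm{Im}\,P(z),\]
with equality only if $z$ is a critical point of $P$. A periodic orbit near the origin therefore consists of critical points of $P$, and on such points $\phi=L$. If $z$ belongs to such an orbit, it is periodic for $L$, so $z_j=0$ for $j\notin J$. For $j\in J$, the equation $\partial P/\partial z_j=0$ gives $z_j=0$ as well. Thus (P1) fails.\qed

\subsection{Analytic germs}
We prove Theorem \ref{ThmAnalytic}, using the following result of Raissy \cite{Rs}, which extends a theorem of R\"ussmann \cite{Ru}.

\begin{Prop}\label{PropBrjuno}
A germ of a biholomorphism fixing the origin is holomorphically linearizable if it is formally linearizable, its linear part is diagonalizable, and its eigenvalues satisfy \eqref{EqBrjuno}.
\end{Prop}

Suppose that (P1) fails. By Theorem \ref{ThmMain}, $\phi$ is formally linearizable. Proposition \ref{PropBrjuno}, applied to the complexification of $\phi$, gives a holomorphic germ $\Psi$ on $\R^{2n}\otimes\C$ with $\Psi\circ\phi=L\Psi$. We may assume that $D\Psi(0)=I$. Since $\phi$ and $L$ are real, the real part of $\Psi|_{\R^{2n}}$ solves the same equation. It is tangent to the identity, so it is a real analytic conjugacy.

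Conversely, by Lemma \ref{LmDual} the only periodic point of $L$ is $0$. So (P1) fails for any germ conjugate to $L$.\qed

\subsection{Systems with finitely many periodic orbits}
We prove Theorem \ref{ThmFinite}. In view of Theorem \ref{ThmMain}, it is enough to find two simple periodic orbits whose linearized return maps are elliptic and satisfy \eqref{EqCone}. Indeed, (P1) for a return map would give infinitely many simple periodic orbits.

\subsubsection{The cone condition from the index}
We recall some facts from \cite{SZ} and Chapter I of \cite{E}. Let $A\in\mathrm{Sp}(2n)$ have no root of unity as an eigenvalue. List its Krein-positive eigenvalues on the unit circle, with multiplicity, as $e^{2\pi i\al_1},\ldots,e^{2\pi i\al_s}$, where $s\le n$. The Krein-negative eigenvalues are their conjugates. For $A=R_\theta$ the Krein-positive eigenvalues are the $e^{i\theta_j}$. If all eigenvalues lie on the unit circle and none is of both kinds, then $A$ is elliptic.

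Consider a path from $I$ to $A$ with mean index $\Delta$. The Conley--Zehnder index of its $k$-th iterate is
\begin{equation}\label{EqIndex}
\mu(k)=k\Delta+E_A(k),\qquad E_A(k)=\sum_{j=1}^s\big(1-2\{k\al_j\}\big),
\end{equation}
where $\{\cdot\}$ is the fractional part. Note that $|E_A(k)|<n$ and $E_A(-k)=-E_A(k)$ for $k\neq0$.

\begin{Lm}\label{LmIndex}
If $|E_A(k_\nu)|\to n$ for a sequence of positive integers $k_\nu$, then $A$ is symplectically conjugate to a rotation $R_\theta$ satisfying \eqref{EqCone}.
\end{Lm}
\begin{proof}
Neither conclusion changes when $A$ is replaced by $A^{-1}$. After passing to a subsequence, we may thus assume that $E_A(k_\nu)\to n$. Then $s=n$, and the positive numbers $\{k_\nu\al_j\}$ tend to $0$.

For large $\nu$, the Krein-positive eigenvalues of $A^{k_\nu}$ lie in the open upper half plane and the Krein-negative ones in the lower half plane. So $A^{k_\nu}$ is elliptic. Then $A$ lies in a compact subgroup of $\mathrm{Sp}(2n)$, and it is conjugate to $R_\theta$ with $\theta_j=2\pi\al_j$.

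If $m\in\Lambda\cap\Z^n_{\ge0}$ were nonzero, the numbers $\sum_jm_j\{k_\nu\al_j\}$ would be positive integers tending to $0$, which is impossible.
\end{proof}

\subsubsection{Proof of case (a)}
We use two standard facts about a nondegenerate Hamiltonian diffeomorphism of $\C P^n$ (see Section 3 of \cite{GG2}). First, a change of capping changes both indices of an orbit by the same multiple of $2(n+1)$. Second, the Floer homology graded by the Conley--Zehnder index is nonzero in degrees $n$ and $-n$, so there are capped $1$-periodic orbits of these two indices.

Let $\varphi$ be the diffeomorphism, and let $p$ be a common multiple of the minimal periods of its periodic points. Fix a capping for each fixed point $x$ of $\varphi^p$, and let $\Delta_x$ be its mean index. By Dirichlet's theorem, there are $k_\nu\to\infty$ such that $k_\nu\Delta_x\to0$ in $\R/2(n+1)\Z$ for all $x$.

The fixed points of $\varphi^{pk_\nu}$ are those of $\varphi^p$. One of them, with a suitable capping, has index $n$ for $\varphi^{pk_\nu}$. By \eqref{EqIndex} its mean index lies in $(0,2n)$. The distance from this mean index to $2(n+1)\Z$ tends to $0$, so the mean index itself tends to $0$. The same reasoning applies to the index $-n$.

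After passing to a subsequence, we get fixed points $x_+,x_-$ of $\varphi^p$ such that
\[E_{D\varphi^p(x_\pm)}(k_\nu)\to\pm n.\]
The two matrices are not symplectically conjugate, so $x_+$ and $x_-$ lie on different orbits of $\varphi$. Each matrix is a power of the linearized return map of the corresponding simple orbit, and $E_{A^l}(k)=E_A(lk)$. Hence Lemma \ref{LmIndex} applies to both return maps.

\subsubsection{Proof of case (b)}
The positive $S^1$-equivariant symplectic homology of a star-shaped domain in $\R^{2n+2}$ is nonzero in the degrees $n+2,n+4,\ldots$. For a nondegenerate Reeb flow, each of these numbers is therefore the index of a closed orbit, possibly iterated \cite{GK,GG3}.

Let $x_1,\ldots,x_a$ be the simple orbits. Let $A_i$ be the linearized return map of $x_i$, and let $\mu_i(k)$, $\Delta_i$ and $\al_{ij}$ be the data of \eqref{EqIndex}. Dynamical convexity gives $\mu_i(k)\ge n+2$ for all $k\ge1$, and hence $\Delta_i>2$.

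By Dirichlet's theorem, there are even integers $D_\nu\to\infty$ such that all the numbers $D_\nu/\Delta_i$ and $D_\nu\al_{ij}/\Delta_i$ tend to $0$ modulo $1$. Let $k_{i\nu}$ be the integer nearest to $D_\nu/\Delta_i$. Then
\[k_{i\nu}\Delta_i-D_\nu\to0,\qquad\mathrm{dist}(k_{i\nu}\al_{ij},\Z)\to0.\]

For large $\nu$ there is an orbit of index $D_\nu+n$. Write it as the iterate of $x_i$ of order $k_{i\nu}+l$. By \eqref{EqIndex}, $l$ is bounded, so we may assume that $i$ and $l$ do not depend on $\nu$. If $l\ne0$, then $l\al_{ij}\notin\Z$, and \eqref{EqIndex} gives
\[n=\mu_i(k_{i\nu}+l)-D_\nu\longrightarrow l\Delta_i+E_{A_i}(l)=\mathrm{sign}(l)\,\mu_i(|l|).\]
This contradicts $\mu_i(|l|)\ge n+2$. Hence $l=0$ and $E_{A_i}(k_{i\nu})\to n$.

Along a further subsequence, the same argument for the index $D_\nu-n$ gives $i'$ with $E_{A_{i'}}(k_{i'\nu})\to-n$. The two limits differ, so $i'\ne i$. Lemma \ref{LmIndex} applies to $A_i$ and $A_{i'}$, and Theorem \ref{ThmFinite} follows.\qed

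\begin{thebibliography}{BSWX}
\bibitem[AK]{AK} D. Anosov, A. Katok, New examples in smooth ergodic theory. Ergodic diffeomorphisms, Trans. Moscow Math. Soc. 23 (1970), 1--35.
\bibitem[AR]{AR} A. Ambrosetti, P. Rabinowitz, Dual variational methods in critical point theory and applications, J. Funct. Anal. 14 (1973), 349--381.
\bibitem[B]{B} G. D. Birkhoff, \emph{Dynamical Systems}, AMS Colloquium Publications 9, 1927.
\bibitem[BB]{BB} D. Bambusi, M. Berti, A Birkhoff--Lewis type theorem for some Hamiltonian PDEs, SIAM J. Math. Anal. 37 (2005), 83--102.
\bibitem[BF]{BF} V. Benci, D. Fortunato, A ``Birkhoff--Lewis'' type result for a class of Hamiltonian systems, Manuscripta Math. 59 (1987), 441--456.
\bibitem[BL]{BL} G. D. Birkhoff, D. C. Lewis, On the periodic motions near a given periodic motion of a dynamical system, Ann. Mat. Pura Appl. 12 (1934), 117--133.
\bibitem[BSWX]{BSWX} S. Bai, E. Shelukhin, N. Wilkins, G. Xu, Quantum Steenrod powers and Hamiltonian maps, arXiv:2607.25960.
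\bibitem[CZ]{CZ} C. Conley, E. Zehnder, The Birkhoff--Lewis fixed point theorem and a conjecture of V. I. Arnold, Invent. Math. 73 (1983), 33--49.
\bibitem[E]{E} I. Ekeland, \emph{Convexity Methods in Hamiltonian Mechanics}, Springer, 1990.
\bibitem[FK]{FK} B. Fayad, A. Katok, Constructions in elliptic dynamics, Ergodic Theory Dynam. Systems 24 (2004), 1477--1520.
\bibitem[G]{G} V. Ginzburg, The Conley conjecture, Ann. of Math. 172 (2010), 1127--1180.
\bibitem[GG1]{GG1} V. Ginzburg, B. G\"urel, On the generic existence of periodic orbits in Hamiltonian dynamics, J. Mod. Dyn. 3 (2009), 595--610.
\bibitem[GG2]{GG2} V. Ginzburg, B. G\"urel, The Conley conjecture and beyond, Arnold Math. J. 1 (2015), 299--337.
\bibitem[GG3]{GG3} V. Ginzburg, B. G\"urel, Lusternik--Schnirelmann theory and closed Reeb orbits, Math. Z. 295 (2020), 515--582.
\bibitem[GK]{GK} J. Gutt, J. Kang, On the minimal number of periodic orbits on some hypersurfaces in $\R^{2n}$, Ann. Inst. Fourier 66 (2016), 2485--2505.
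\bibitem[GV]{GV} V. Gelfreich, A. Vieiro, Discrete averaging for discrete time dynamical systems, arXiv:2603.10737.
\bibitem[H]{H} N. Hingston, Subharmonic solutions of Hamiltonian equations on tori, Ann. of Math. 170 (2009), 529--560.
\bibitem[HO]{HO} X. Hu, Y. Ou, Stability of closed characteristics on compact convex hypersurfaces in $\R^{2n}$, J. Fixed Point Theory Appl. 19 (2017), 585--600.
\bibitem[LZ]{LZ} Y. Long, C. Zhu, Closed characteristics on compact convex hypersurfaces in $\R^{2n}$, Ann. of Math. 155 (2002), 317--368.
\bibitem[M1]{M1} J. Moser, New aspects in the theory of stability of Hamiltonian systems, Comm. Pure Appl. Math. 11 (1958), 81--114.
\bibitem[M2]{M2} J. Moser, Proof of a generalized form of a fixed point theorem due to G. D. Birkhoff, in \emph{Geometry and Topology}, Lecture Notes in Math. 597, Springer, 1977, 464--494.
\bibitem[OP]{OP} B. Albach et al., Open problems in billiards and quantitative symplectic geometry, arXiv:2602.12896.
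\bibitem[Ra]{Ra} P. Rabinowitz, On subharmonic solutions of Hamiltonian systems, Comm. Pure Appl. Math. 33 (1980), 609--633.
\bibitem[Rs]{Rs} J. Raissy, Brjuno conditions for linearization in presence of resonances, arXiv:0911.4341.
\bibitem[Ru]{Ru} H. R\"ussmann, Stability of elliptic fixed points of analytic area-preserving mappings under the Bruno condition, Ergodic Theory Dynam. Systems 22 (2002), 1551--1573.
\bibitem[SM]{SM} C. L. Siegel, J. Moser, \emph{Lectures on Celestial Mechanics}, Springer, 1971.
\bibitem[SZ]{SZ} D. Salamon, E. Zehnder, Morse theory for periodic solutions of Hamiltonian systems and the Maslov index, Comm. Pure Appl. Math. 45 (1992), 1303--1360.
\bibitem[W]{W} M. Willem, \emph{Minimax Theorems}, Birkh\"auser, 1996.
\end{thebibliography}
\end{document}
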